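\documentclass[centertags,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem*{convention}{Convention}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem{ex}{Example}

\newcommand{\mr}{{\mathbb R}}
\newcommand{\mc}{{\mathbb C}}
\newcommand{\mz}{{\mathbb Z}}
\newcommand{\cp}{{\mathbb{CP}}}
\newcommand{\cn}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title[Eigenvalues of linear multiplicity]{Eigenvalues of linear multiplicity in positive Ricci curvature via Landau levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how fast the multiplicity of the $k$th Laplace eigenvalue can grow on closed manifolds of non-negative Ricci curvature and fixed dimension $n\ge 26$. The maximal multiplicity is of exact order $k$, so neither the bound $O(k^{1-1/n})$, valid for each single metric, nor any other sublinear bound holds uniformly. Our examples carry a Landau level in a thin layer, and we locate this level in the spectrum by means of covering numbers. In contrast, we show that for non-negative sectional curvature the multiplicities are uniformly $o(k)$ in every dimension.
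\end{abstract}

\maketitle

\section{Introduction}

The Laplacian of a closed connected Riemannian manifold $M$ of dimension $n$ has discrete spectrum $0=\lambda_0<\lambda_1\le\lambda_2\le\ldots$. The classical remainder estimate in Weyl's law \cite{Avakumovic,Hormander} shows that the multiplicity $m_k(M)$ of $\lambda_k$ satisfies
\begin{equation}\label{eq:weyl}
 m_k(M)\le C_M\,k^{1-\frac1n},
\end{equation}
and the round sphere shows that the exponent cannot be lowered. One would like to know how much of \eqref{eq:weyl} survives if the constant is required to be independent of the metric. On a given surface there are bounds which are linear in $k$, see Besson \cite{Besson}. For $n\ge3$ some geometric assumption is needed, since by a theorem of Colin de Verdi\`ere \cite{CdV} any finite part of the spectrum can be prescribed. The standard assumption is a lower bound on the Ricci curvature. An account of the resulting multiplicity bounds, with a discussion of related open problems, has been given by Hassannezhad, Kokarev and Polterovich \cite{HKP}.

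In this paper we study the basic extremal quantity of this theory,
$$ \mu_n(k):=\sup\{m_k(M): M \text{ closed and connected},\ \dim M=n,\ \Ric\ge0\}.$$
The eigenvalue estimates of Cheng \cite{Cheng} and Gromov \cite{Gromov} combine to give $\mu_n(k)\le C_nk^n$, and Lee and Makarychev \cite{LM} obtained a polynomial bound by a covering argument. The heat kernel estimates of Li and Yau \cite{LY} yield the better bound $\mu_n(k)\le C_nk$ (we recall the argument in Lemma \ref{lem:cov}). In the other direction, we know of no earlier example which beats the order $k^{1-1/n}$ of the sphere. This leaves the problem of finding the true order of $\mu_n(k)$, and in particular of deciding whether it is sublinear.

We solve this problem in all dimensions $n\ge26$. Namely, Theorem \ref{thm:1} below shows that
\begin{equation}\label{eq:main}
 c_n\,k\le \mu_n(k)\le C_n\,k,\qquad k\ge1,
\end{equation}
with $c_n>0$. The lower bound is attained on simply connected manifolds of strictly positive Ricci curvature, and for $n\ge35$ on the fixed manifold $S^2\times S^{n-2}$. Thus a single eigenvalue of arbitrarily high index can make up a fixed proportion of the spectrum up to that point. In particular, Weyl's law has no uniform version in this class, whatever continuous main term one allows (Corollary \ref{cor:1}).

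Let us describe the examples and their origins. The multiple eigenvalue is the lowest Landau level of a circle bundle of large degree over a complex projective space. Such a level has about one state per ball of the size of a wavelength, which is what linear multiplicity requires. However, the bundle has strongly negative Ricci curvature (Example \ref{ex:1}). We therefore let it shrink along an additional variable and restore positivity by means of a very thin sphere. This way of producing positive Ricci curvature goes back to Nabonnand \cite{Nabonnand} and, for nilpotent fibres, to Wei \cite{Wei}. Pan and Wei \cite{PW} discovered that it can produce limit spaces whose singular set has larger dimension than the regular set (see \cite{Pan} for a compact version), and Dai, Honda, Pan and Wei \cite{DHPW} showed that the singular set can then dominate the eigenvalue asymptotics. Our warping functions are of the type used in these papers. What we add is that the dominating layer can be given a completely degenerate spectral band, whose position in the spectrum can be controlled for every $k$.

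The situation changes if we strengthen the curvature assumption. In Theorem \ref{thm:2} we prove that for all $\eps>0$ and all closed $n$-manifolds of non-negative \emph{sectional} curvature
\begin{equation}\label{eq:sec}
 m_k(M)\le \eps k+C_{n,\eps},\qquad k\ge1.
\end{equation}
In particular $\mu_2(k)=o(k)$. The order of $\mu_n(k)$ for $3\le n\le25$ is not decided by our results. We also point out that our examples collapse, so they say nothing about multiplicity bounds which involve a lower bound on the volume.

The paper is organized as follows. Section \ref{sec:prelim} contains the estimates relating eigenvalues to covering numbers and the curvature formulas we need. In Section \ref{sec:ricci} we construct the examples and prove \eqref{eq:main}. Section \ref{sec:sec} is devoted to \eqref{eq:sec}.

\section{Preliminaries}\label{sec:prelim}

All manifolds $M$ are closed, connected and of dimension $n\ge2$. We write $B(x,\rho)$ for open metric balls, $p_t(x,y)$ for the heat kernel and
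$$\cn_M(\lambda):=\#\{i\ge0:\lambda_i\le\lambda\}$$
for the eigenvalue counting function. The letters $c,C$ denote positive constants which depend on $n$ only and may change from line to line. We write $X\asymp Y$ if $cY\le X\le CY$.

\subsection{Covering numbers}

Let $\cov_M(\rho)$ be the least number of balls of radius $\rho$ which cover $M$. Assume that $\Ric\ge0$. The Bishop--Gromov inequality states that $\vol B(x,t\rho)\le t^n\vol B(x,\rho)$ for $t\ge1$. It implies that each ball of radius $t\rho$ is covered by $Ct^n$ balls of radius $\rho$, so
\begin{equation}\label{eq:doubling}
 \cov_M(\rho)\le Ct^n\cov_M(t\rho),\qquad t\ge1.
\end{equation}
Since $B(z,t\rho)\subset B(x,2t\rho)$ for $x\in B(z,t\rho)$, it also implies that
\begin{equation}\label{eq:int}
 \int_{B(z,t\rho)}\frac{dx}{\vol B(x,\rho)}\le(2t)^n,\qquad t\ge1.
\end{equation}
Moreover, it shows that the Rayleigh quotient of $(R-d(z,\cdot))_+$ is at most $2^{n+2}R^{-2}$. By the min-max principle,
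\begin{equation}\label{eq:balls}
 \lambda_k\le 2^{n+2}R^{-2}\quad\text{if $M$ contains $k+1$ disjoint balls of radius $R$.}
\end{equation}
Finally, we need the following heat kernel bound.

\begin{thm*}[Li and Yau \cite{LY}]
If $\Ric\ge0$, then
\begin{equation}\label{eq:LY}
 p_t(x,x)\le \frac{C}{\vol B(x,\sqrt t)},\qquad x\in M,\ t>0.
\end{equation}
\end{thm*}

The next lemma is well known, compare \cite{Gromov,CKP}.

\begin{lemma}\label{lem:cov}
If $\Ric\ge0$, then for all $\lambda>0$ and $k\ge1$
$$\cn_M(\lambda)\le C\cov_M(\lambda^{-1/2})\qquad\text{and}\qquad\cov_M(\lambda_k^{-1/2})\le Ck.$$
In particular, $m_k(M)\le\cn_M(\lambda_k)\le Ck$.
\end{lemma}

\begin{proof}
We have $\cn_M(\lambda)\le e\int_Mp_{1/\lambda}(x,x)\,dx$, so the first estimate follows from \eqref{eq:LY} and \eqref{eq:int}. Next, let $R^2=2^{n+3}/\lambda_k$. By \eqref{eq:balls}, a maximal set of points with mutual distances at least $2R$ has at most $k$ elements. Hence $\cov_M(2R)\le k$, and \eqref{eq:doubling} gives the second estimate.
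\end{proof}

\subsection{Sphere bundles over projective spaces}

Let $j,L\ge1$ and $N\ge2$ be integers. We write the round metric of $S^{2j+1}\subset\mc^{j+1}$ as $\eta^2+g_{FS}$. Here $\eta$ is dual to the unit Hopf field and $g_{FS}$ is the pull-back of the Fubini--Study metric of $\cp^j$, which has Einstein constant $2j+2$. The lens space $P_L:=S^{2j+1}/\mz_L$, where $\mz_L$ acts by scalars, is a circle bundle over $\cp^j$. For numbers $a,b>0$ the metric $L^2a^2\eta^2+b^2g_{FS}$ on $P_L$ has fibres of length $2\pi a$. Its Ricci curvatures in the vertical and horizontal directions are
\begin{equation}\label{eq:berger}
 2j\kappa^2\quad\text{and}\quad\frac{2j+2}{b^2}-2\kappa^2,\qquad\text{where }\kappa:=\frac{La}{b^2}.
\end{equation}

Let $M_L$ be obtained from $[0,\frac\pi2]\times P_L\times S^N$ by collapsing $S^N$ at $r=0$ and the circle fibres of $P_L$ at $r=\frac\pi2$. This is the bundle over $\cp^j$ associated with $P_L$ and with the rotation action of the circle on $S^{N+2}\subset\mc\oplus\mr^{N+1}$. So $M_L$ is closed, simply connected and of dimension $2j+N+2$. If $j=1$ and $L$ is even, then the bundle is trivial because $\pi_1(SO(N+3))=\mz_2$, and $M_L$ is diffeomorphic to $S^2\times S^{N+2}$.

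We consider metrics of the form
\begin{equation}\label{eq:metric}
 g=dr^2+L^2a(r)^2\eta^2+b(r)^2g_{FS}+f(r)^2g_{S^N},
\end{equation}
with smooth functions $a,b,f$ which are positive on $[0,\frac\pi2]$, except that $f(0)=a(\frac\pi2)=0$. Such a metric is smooth on $M_L$ if
\begin{enumerate}
\item[(i)] about $r=0$, the functions $a,b$ are even and $f$ is odd with $f'(0)=1$,
\item[(ii)] about $r=\frac\pi2$, the functions $b,f$ are even and $a$ is odd with $a'(\frac\pi2)=-1$.
\end{enumerate}
Its Ricci tensor is diagonal with respect to the four summands in \eqref{eq:metric}, with eigenvalues
\begin{align}
 R_0&=-\frac{a''}a-2j\frac{b''}b-N\frac{f''}f,\label{eq:R0}\\
 R_1&=2j\kappa^2-\frac{a''}a-\frac{a'}a\Big(2j\frac{b'}b+N\frac{f'}f\Big),\label{eq:R1}\\
 R_2&=\frac{2j+2}{b^2}-2\kappa^2-\frac{b''}b-\frac{b'}b\Big(\frac{a'}a+(2j-1)\frac{b'}b+N\frac{f'}f\Big),\label{eq:R2}\\
 R_3&=(N-1)\frac{1-f'^2}{f^2}-\frac{f''}f-\frac{f'}f\Big(\frac{a'}a+2j\frac{b'}b\Big).\label{eq:R3}
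\end{align}
A general reference for these facts is \cite[Chapter 9]{Besse}.

Finally, let $\mathcal P_L$ be the space of homogeneous holomorphic polynomials of degree $L$ on $\mc^{j+1}$. It is an irreducible representation of $U(j+1)$ with
\begin{equation}\label{eq:dim}
 \dim\mathcal P_L=\binom{L+j}j\ge\frac{L^j}{j!},
\end{equation}
and its elements define functions on $P_L$. On the round sphere they have eigenvalue $L(L+2j)$, of which $L^2$ comes from the Hopf direction and $2jL$ from the horizontal directions. For the metric $L^2a^2\eta^2+b^2g_{FS}$ they therefore have eigenvalue
\begin{equation}\label{eq:landau}
 \frac1{a^2}+\frac{2jL}{b^2}.
\end{equation}
This is the lowest Landau level.

\section{Multiplicities under a Ricci curvature bound}\label{sec:ricci}

The following theorem is our main result. Together with Lemma \ref{lem:cov} it proves \eqref{eq:main}.

\begin{thm}\label{thm:1}
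Let $n\ge26$. Then there exists $c_n>0$ such that for every $k\ge1$ there is a closed simply connected Riemannian $n$-manifold $M$ with
$$\Ric\ge\tfrac25,\qquad\diam M\ge\tfrac\pi2\qquad\text{and}\qquad m_k(M)\ge c_nk.$$
If $n\ge35$, then $M$ can be chosen diffeomorphic to $S^2\times S^{n-2}$.
\end{thm}

Before we start the construction, let us see why the circle bundle alone is not enough.

\begin{ex}\label{ex:1}
On $P_L$ take $a=1$ and $b=\sqrt L$. By \eqref{eq:dim} and \eqref{eq:landau} the eigenvalue $2j+1$ has multiplicity at least $L^j/j!$, while $P_L$ is covered by $O(L^j)$ unit balls. So the multiplicity is comparable to the covering number at the scale of a wavelength. However, by \eqref{eq:berger} the horizontal Ricci curvature tends to $-2$ as $L\to\infty$, while the diameter tends to infinity.
\end{ex}

We will place a rescaled copy of such a bundle near $r=0$ in \eqref{eq:metric} and let $b$ and $a$ decay like $r^{-\alpha}$ and $r^{-\gamma}$. The choice $\gamma=1+2\alpha$ makes $\kappa$ of order at most $1/r$, and the condition $2j\alpha>1$ keeps most of the covering number near $r=0$.

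\begin{convention}
In this section we let either
$$(j,\alpha,N)=\big(3,\tfrac7{40},n-8\big),\ n\ge26,\qquad\text{or}\qquad(j,\alpha,N)=\big(1,\tfrac{51}{100},n-4\big),\ n\ge35.$$
We set $\gamma:=1+2\alpha$ and $A:=\frac N2-2j\alpha$. Moreover, $L\ge6$ is an integer and $0<\delta\le1/L$.
\end{convention}

In both cases $\dim M_L=n$, and
\begin{gather}
 2j\alpha>1,\label{eq:c1}\\
 \tfrac N4-\gamma(\gamma+1)-2j\alpha(\alpha+1)\ge0,\label{eq:c2}\\
 \tfrac12(A+1)-3\gamma\ge\tfrac25,\label{eq:c3}\\
 \alpha(A-\gamma-1)\ge\tfrac12.\label{eq:c4}
\end{gather}
Indeed, the left-hand sides are non-decreasing in $N$. For $j=3$, $N=18$ they equal $1.05$, $0.09375$, $0.425$ and $0.98$, and for $j=1$, $N=31$ they equal $1.02$, $0.1094$, $1.68$ and $5.8446$.

To define the metric, put
$$E_\sigma(t):=\frac{\sigma t}{(t^2+\sigma^4)^{1/4}},\qquad v(r):=\Big(\frac{1+\delta^2}{\sin^2r+\delta^2}\Big)^{1/2},\qquad\tau:=\delta^{1+\gamma}.$$
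The function $E_\sigma$ is odd with $E_\sigma'(0)=1$, and $0\le E_\sigma(t)\le\min(t,\sigma)$ on $[0,1]$. Let $M_{L,\delta}$ be the manifold $M_L$ with the metric \eqref{eq:metric} given by
\begin{equation}\label{eq:abf}
 a:=E_\tau(\cos r)\,v^\gamma,\qquad b:=\sqrt{3L\tau}\;v^\alpha,\qquad f:=E_\delta(\sin r).
\end{equation}
Since $v(\frac\pi2)=1$, conditions (i) and (ii) hold, so the metric is smooth. From $(\delta v)^2\le1+\delta^2\le\frac{37}{36}$ we obtain
\begin{equation}\label{eq:sizes}
 a\le\delta(\delta v)^\gamma\le2\delta,\qquad b^2=3L\delta^2(\delta v)^{2\alpha}\le1,\qquad f\le\delta,\qquad\kappa\le\frac v3.
\end{equation}

\begin{lemma}\label{lem:ricci}
The manifold $M_{L,\delta}$ satisfies $\Ric\ge\frac25$.
\end{lemma}

\begin{proof}
By continuity it suffices to consider $0<r<\frac\pi2$. Set
$$\psi:=-\frac{v'}v=\frac{\sin r\cos r}{\sin^2r+\delta^2},\qquad Z:=\psi\cot r=\frac{\cos^2r}{\sin^2r+\delta^2}.$$
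Then $0<\psi\le\cot r$, so $\psi\tan r\le1$ and $\psi^2\le Z$. Moreover, $\psi'=Z-\psi\tan r-2\psi^2$. For $p>0$ it follows that
\begin{equation}\label{eq:vp}
 \frac{(v^p)''}{v^p}=p^2\psi^2-p\psi'\le p(p+1)Z+p.
\end{equation}

Next, consider $F=E_\sigma(\sin r)$. This is a constant multiple of $\tilde v^{1/2}\sin r$, where $\tilde v,\tilde\psi,\tilde Z$ are defined like $v,\psi,Z$ with $\sigma^2$ in place of $\delta$. Hence $F'/F=\cot r-\frac12\tilde\psi$. Using \eqref{eq:vp} for $\tilde v$ with $p=\frac12$ we obtain
\begin{equation}\label{eq:F}
 \frac12\cot r\le\frac{F'}F\le\cot r,\qquad-\frac{F''}F\ge1+\tilde Z-\Big(\frac34\tilde Z+\frac12\Big)=\frac12+\frac{\tilde Z}4.
\end{equation}
For $\sigma=\delta$ we have $\tilde Z\ge Z$. Since also $f\le\sin r$, this gives
\begin{equation}\label{eq:f}
 \frac{f'}f\ge\frac12\cot r,\qquad0<f'\le1,\qquad-\frac{f''}f\ge\frac12+\frac Z4.
\end{equation}
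Replacing $r$ by $\frac\pi2-r$ in \eqref{eq:F}, we see that $w=E_\tau(\cos r)$ satisfies $\frac12\tan r\le-w'/w\le\tan r$ and $-w''/w\ge\frac12$. For $a=wv^\gamma$ this yields
\begin{equation}\label{eq:a1}
 \frac12\tan r+\gamma\psi\le-\frac{a'}a\le\tan r+\gamma\psi
\end{equation}
and, by \eqref{eq:vp},
\begin{equation}\label{eq:a2}
 -\frac{a''}a=-\frac{w''}w+2\gamma\psi\frac{w'}w-\frac{(v^\gamma)''}{v^\gamma}\ge\frac12-3\gamma-\gamma(\gamma+1)Z.
\end{equation}
Finally,
\begin{equation}\label{eq:b}
 -\frac{b'}b=\alpha\psi,\qquad-\frac{b''}b\ge-\alpha-\alpha(\alpha+1)Z.
\end{equation}

We now insert \eqref{eq:f}--\eqref{eq:b} into \eqref{eq:R0}--\eqref{eq:R3}. First, by \eqref{eq:c2} and \eqref{eq:c3},
$$R_0\ge A+\frac12-3\gamma+\Big(\frac N4-\gamma(\gamma+1)-2j\alpha(\alpha+1)\Big)Z\ge\frac25.$$
Second, we have $2jb'/b+Nf'/f\ge A\cot r$. So by \eqref{eq:c3} and \eqref{eq:c4}
\begin{align*}
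 R_1&\ge\frac12-3\gamma-\gamma(\gamma+1)Z+\Big(\frac12\tan r+\gamma\psi\Big)A\cot r\\
 &=\frac{A+1}2-3\gamma+\gamma(A-\gamma-1)Z\ge\frac25.
\end{align*}
Third, the bracket in \eqref{eq:R2} is at least $(A+\alpha-\gamma)\cot r-\tan r$, and \eqref{eq:sizes} shows that
$$2\kappa^2\le\frac{1}{2(\sin^2r+\delta^2)}\le\frac{Z+1}2.$$
Using $b\le1$ and \eqref{eq:c4} we conclude that
$$R_2\ge2j+2-\frac{Z+1}2-2\alpha+\alpha(A-\gamma-1)Z\ge2j+\frac32-2\alpha\ge2.$$
Lastly, the first and third terms in \eqref{eq:R3} are non-negative, since $0<f'\le1$ and $a',b'<0$. Hence $R_3\ge\frac12$.
\end{proof}

\begin{lemma}\label{lem:level}
The manifold $M_{L,\delta}$ has an eigenvalue $\Lambda_{L,\delta}$ of multiplicity at least $L^j/j!$ which satisfies
\begin{equation}\label{eq:level}
 \frac1{4\delta^2}\le\Lambda_{L,\delta}\le\frac C{\delta^2}.
\end{equation}
For fixed $L$ and $k$, both $\Lambda_{L,\delta}$ and $\lambda_k(M_{L,\delta})$ are continuous functions of $\delta$.
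\end{lemma}

\begin{proof}
The group $U(j+1)$ acts on $M_{L,\delta}$ by isometries, and the action does not depend on $\delta$. Let $\mathcal H$ be the isotypic component of $\mathcal P_L$ in $C^\infty(M_L;\mc)$. The projection onto $\mathcal H$ commutes with the Laplacian, so
$$\Lambda_{L,\delta}:=\inf_{0\ne u\in\mathcal H}\frac{\int|\nabla u|^2}{\int|u|^2}$$
is an eigenvalue with an eigenfunction in $\mathcal H$. Its eigenspace is invariant under $U(j+1)$ and hence contains a copy of $\mathcal P_L$. The bound on the multiplicity now follows from \eqref{eq:dim}.

Every $u\in\mathcal H$ is multiplied by $e^{iL\theta}$ under the Hopf rotation by the angle $\theta$. The generator of this rotation has length $La$, so $|\nabla u|\ge|u|/a\ge|u|/(2\delta)$. This proves the lower bound in \eqref{eq:level}.

For the upper bound we take $u=\chi(r/\delta)\,q$, where $0\ne q\in\mathcal P_L$ and $0\ne\chi\in C_c^\infty(1,2)$ is a fixed real function. Then $u\in\mathcal H$. By \eqref{eq:landau} its Rayleigh quotient equals
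$$\frac{\int\big(\delta^{-2}\chi'(r/\delta)^2+(a^{-2}+2jLb^{-2})\chi(r/\delta)^2\big)\,ab^{2j}f^N\,dr}{\int\chi(r/\delta)^2\,ab^{2j}f^N\,dr}.$$
On $[\delta,2\delta]$ we have $\delta v\asymp1$ and $E_\tau(\cos r)\asymp\tau$. Thus $a\asymp\delta$, $b^2\asymp L\delta^2$ and $f\asymp\delta^{3/2}$ on this interval, and the quotient is at most $C\delta^{-2}$.

Finally, as $\delta'\to\delta$, the quotients of the functions \eqref{eq:abf} for the two parameters tend to $1$ uniformly on $(0,\frac\pi2)$. Hence the quotients of the corresponding Rayleigh quotients tend to $1$ uniformly over all non-constant functions. This proves the continuity statements.
\end{proof}

It remains to count the eigenvalues below $\Lambda_{L,\delta}$. By Lemma \ref{lem:cov} this is a purely metric question.

\begin{lemma}\label{lem:count}
We have $\cn_{M_{L,\delta}}(\Lambda_{L,\delta})\le C(L^j+\delta^{-1})$.
\end{lemma}

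\begin{proof}
For an integer $0\le i\le\pi/(2\delta)$ consider the slab $i\delta\le r\le(i+1)\delta$. There we have $\delta v\le C/(1+i)$, so \eqref{eq:sizes} gives
$$b\le C\delta\beta_i,\qquad\beta_i:=\sqrt L\,(1+i)^{-\alpha}.$$
Cover $\cp^j$ by at most $C(1+\beta_i^{2j})$ Fubini--Study balls of radius $1/\beta_i$. Two points of the slab which lie over the same ball can be joined by moving successively in the $r$-direction, horizontally in $P_L$, along a circle fibre and along $S^N$. By \eqref{eq:sizes} each of the four pieces has length at most $C\delta$. Therefore
$$\cov_{M_{L,\delta}}(C\delta)\le C\sum_{0\le i\le\pi/(2\delta)}\big(1+L^j(1+i)^{-2j\alpha}\big)\le C(\delta^{-1}+L^j),$$
where we used \eqref{eq:c1}. In view of Lemma \ref{lem:ricci}, the claim follows from Lemma \ref{lem:cov}, \eqref{eq:doubling} and \eqref{eq:level}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
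The function $r$ is $1$-Lipschitz, so $\diam M_{L,\delta}\ge\frac\pi2$. By Lemma \ref{lem:ricci}, all manifolds $M_{L,\delta}$ with even $L$ have the required geometric and topological properties (we use $j=1$ for the last assertion). Since $m_k\ge1$, it is enough to treat large $k$.

By Lemma \ref{lem:count} there is a constant $C_0=C_0(n)$ such that
$$\cn_{M_{L,\delta}}(\Lambda_{L,\delta})\le C_0L^j\qquad\text{for }\delta=L^{-j}.$$
Let $L$ be the largest even integer with $C_0L^j\le k$. For large $k$ we have $L\ge6$ and $L^j\ge ck$. At $\delta=L^{-j}$ at most $k$ of the eigenvalues $\lambda_0,\lambda_1,\ldots$ lie in $[0,\Lambda_{L,\delta}]$, so
$$\lambda_k(M_{L,\delta})>\Lambda_{L,\delta}\qquad\text{for }\delta=L^{-j}.$$

Now keep $k$ and $L$ fixed and let $\delta\to0$. The manifold contains $k+1$ disjoint balls of radius $\pi/(4k)$, centred at points with $r=i\pi/(2k)$, $0\le i\le k$. By \eqref{eq:balls} the eigenvalue $\lambda_k(M_{L,\delta})$ stays bounded, whereas $\Lambda_{L,\delta}\to\infty$ by \eqref{eq:level}. By continuity there is a $\delta\in(0,L^{-j})$ with $\lambda_k(M_{L,\delta})=\Lambda_{L,\delta}$. For this $\delta$, Lemma \ref{lem:level} gives $m_k(M_{L,\delta})\ge L^j/j!\ge ck$.
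\end{proof}

\begin{rem}
The dimension restriction comes from \eqref{eq:c1} and \eqref{eq:c2}. With $\gamma=1+2\alpha$ they force $N>12+14/j+4/j^2$, and the least value of $2j+N+2$ compatible with this is $26$. We have no reason to believe that $26$ is the smallest dimension in which \eqref{eq:main} holds.
\end{rem}

On collapsed manifolds one does not expect the usual main term in Weyl's law to be accurate, but one might hope to replace it by a more flexible expression, built for instance from the volumes of balls of radius $\lambda^{-1/2}$. The next corollary rules this out.

\begin{cor}\label{cor:1}
Let $n\ge26$. There exists $c>0$ such that for every $k\ge1$ there is a closed $n$-manifold $M$ with $\Ric>0$ and the following property: every continuous function $W:(0,\infty)\to\mr$ satisfies
$$\sup_{\lambda:\ \cn_M(\lambda)\ge k}\frac{|\cn_M(\lambda)-W(\lambda)|}{\cn_M(\lambda)}\ge c.$$
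\end{cor}

\begin{proof}
Take $M=M_{L,\delta}$ with $\delta=L^{-j}$, and write $\Lambda=\Lambda_{L,\delta}$. By \eqref{eq:balls} and \eqref{eq:level} we have $\lambda_k<\Lambda$ for large $L$. By Lemmas \ref{lem:level} and \ref{lem:count}, the function $\cn_M$ jumps at $\Lambda$ by at least $2c\,\cn_M(\Lambda)$, with $c=c(n)>0$. So $W(\Lambda)$ differs from one of the two one-sided limits of $\cn_M$ by at least $c\,\cn_M(\Lambda)$.
\end{proof}

\section{The sectional curvature case}\label{sec:sec}

We now show that Theorem \ref{thm:1} has no analogue for sectional curvature. No assumption on the volume or the diameter is needed.

\begin{thm}\label{thm:2}
For every $n\ge2$ and $\eps>0$ there exists $C_{n,\eps}$ such that all closed $n$-manifolds $M$ of non-negative sectional curvature satisfy
$$m_k(M)\le\eps k+C_{n,\eps},\qquad k\ge1.$$
\end{thm}

The idea is that a point on a long, almost straight path contributes little to any single eigenvalue, and that all other points lie in a bounded number of balls. Let $(\varphi_i)$ be a real orthonormal basis of eigenfunctions and set
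$$V(x):=\vol B(x,1),\qquad\nu_x:=V(x)\sum_i\varphi_i(x)^2\,\delta_{\lambda_i},$$
where $\delta_\lambda$ is the unit mass at $\lambda$. The Laplace transform of $\nu_x$ is $t\mapsto V(x)p_t(x,x)$. So \eqref{eq:LY} gives
\begin{equation}\label{eq:nu}
 \nu_x(\{1\})\le C,\qquad x\in M.
\end{equation}
For $R\ge1$ we call $x$ \emph{$R$-straight} if there are points $y,z$ at distance at least $R$ from $x$ such that the Euclidean triangle with the same side lengths as $yxz$ has angle at least $\pi-1/R$ at $x$.

\begin{lemma}\label{lem:straight}
For every $\eps>0$ there exists $R=R(n,\eps)$ such that $\nu_x(\{1\})\le\eps$ for every $R$-straight point $x$ of a closed $n$-manifold of non-negative sectional curvature.
\end{lemma}

\begin{proof}
Otherwise there are such manifolds $M_i$ with $i$-straight points $x_i$ and $\nu_{x_i}(\{1\})>\eps$. Passing to a subsequence, we can assume that $(M_i,x_i,\vol/V(x_i))$ converges in the pointed measured Gromov--Hausdorff sense to an $\mathrm{RCD}(0,n)$ space $X$ with base point $x$. By Toponogov's theorem the comparison angle at $x_i$ does not decrease when the other two vertices move towards $x_i$ along minimizing geodesics. Hence these geodesics subconverge to a line through $x$.

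We use three known facts. An $\mathrm{RCD}(0,n)$ space which contains a line splits, as a metric measure space, as $\mr\times Y$, where $Y$ is an $\mathrm{RCD}(0,n-1)$ space or a point \cite{CC,Gigli}. The heat kernel of this product is the product of the heat kernels \cite{AGS}. And heat kernels converge pointwise along convergent sequences of $\mathrm{RCD}(0,n)$ spaces \cite{AHT}. Writing $x=(0,y)$, we thus have
$$\lim_{i\to\infty}\int e^{-ts}\,d\nu_{x_i}(s)=(4\pi t)^{-1/2}\,p_t^Y(y,y),\qquad t>0.$$
The first factor on the right is the Laplace transform of $ds/(2\pi\sqrt s)$. The second is completely monotone by the spectral theorem, so it is the Laplace transform of a positive measure on $[0,\infty)$. The convolution $\nu$ of these two measures has no atoms. By the continuity theorem for Laplace transforms, $\nu_{x_i}\to\nu$ vaguely. Therefore $\limsup_i\nu_{x_i}(\{1\})\le\nu(\{1\})=0$, a contradiction.
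\end{proof}

Packing statements like the following one are well known in Alexandrov geometry, see e.g.\ \cite{LN} for much finer results. We give the short proof.

\begin{lemma}\label{lem:few}
Let $M$ have non-negative sectional curvature and let $R\ge1$. Then the points of $M$ which are not $R$-straight can be covered by $C_{n,R}$ balls of radius $R$.
\end{lemma}

\begin{proof}
Let $S_0$ be a maximal set of such points with mutual distances at least $R$. It suffices to bound $\#S_0$. Put $\theta=1/(2R)$ and choose $J=J(n,R)$ such that among any $J+1$ unit vectors in $\mr^n$ two form an angle less than $\theta$. By the Bishop--Gromov inequality there is $K=K(n,R)$ such that each subset of $M$ of diameter $D$ is a union of $K$ sets of diameter at most $\theta D/4$.

Suppose that $\#S_0\ge2K^J$. Then we find $S_0\supset S_1\supset\ldots\supset S_J$ with $\#S_J\ge2$ and $\diam S_{i+1}\le\frac\theta4\diam S_i$. Choose $y\in S_J$ and $x_i\in S_i$ with $d(y,x_i)\ge\frac12\diam S_i$. Then
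$$0<d(y,x_l)\le\tfrac\theta2\,d(y,x_i),\qquad i<l.$$
For some $i<l$, minimizing geodesics from $y$ to $x_i$ and to $x_l$ form an angle less than $\theta$. By Toponogov's theorem, the Euclidean comparison triangle of $yx_lx_i$ has angle less than $\theta$ at $y$. Its angle at $x_i$ is at most $\arcsin(\theta/2)\le\theta$. So its angle at $x_l$ is at least $\pi-1/R$. Since the three vertices are distinct points of $S_0$, the point $x_l$ is $R$-straight, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
After rescaling the metric we have $\lambda_k=1$, so
$$m_k(M)=\int_M\nu_x(\{1\})\,\frac{dx}{V(x)}.$$
Let $R=R(n,\eps)$ be as in Lemma \ref{lem:straight}. By \eqref{eq:int} and Lemma \ref{lem:cov}, the $R$-straight points contribute at most $2^n\eps\cov_M(1)\le C\eps k$ to this integral. By \eqref{eq:nu}, Lemma \ref{lem:few} and \eqref{eq:int}, the remaining points contribute at most $C\,C_{n,R}(2R)^n$. Replacing $\eps$ by $\eps/C$ completes the proof.
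\end{proof}

\begin{rem}
Since Lemma \ref{lem:straight} is proved by compactness, we obtain no rate in Theorem \ref{thm:2}. In particular, it does not decide whether \eqref{eq:weyl} holds with a constant depending only on $n$ when the sectional curvature is non-negative.
\end{rem}

\end{document}
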